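\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbH}{\mathbb H}
\newcommand{\bbE}{\mathbb E}
\newcommand{\calm}{\mathcal M}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\supn}[1]{\lVert #1\rVert_\infty}
\newcommand{\lipvol}[1]{\lVert #1\rVert_{\mathrm{Lip}}}
\newcommand{\rk}{\operatorname{rk}_{\bbQ}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dvol}{dvol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\const}{const}
\DeclareMathOperator{\Ricci}{Ricci}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
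\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setup}[theorem]{Setup}
\numberwithin{equation}{section}

\title[Simplicial volume in $\bbQ$-rank at most two]{Degree theorems and simplicial volume for locally symmetric spaces of $\bbQ$-rank at most two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a locally symmetric space of non-compact type and finite volume has positive simplicial volume if and only if its $\bbQ$-rank is at most~$2$. This gives a degree theorem for all proper maps to these spaces. The product of two once-punctured tori has simplicial volume~$6$. In contrast, the relative simplicial volume of the compactification is positive if and only if the $\bbQ$-rank is at most~$1$. To prove this we show that group epimorphisms induce isometric injections on bounded cohomology in every degree.
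\end{abstract}

\maketitle

\section{Introduction and statement of results}

\noindent
The \emph{simplicial volume} of an $n$-manifold $M$ without boundary is
\[ \norm M=\inf\bigl\{|z|_1;~\text{$z$ locally finite real fundamental cycle of $M$}\bigr\}. \]
A proper map $f:N\to M$ satisfies $|\deg f|\cdot\norm M\le\norm N$. If $N$ is complete and $\Ricci(N)\ge-(n-1)$, then $\norm N\le(n-1)^nn!\vol(N)$ by Gromov~\cite{gromov}. So every estimate of the form
\[ \norm M\ge\const_n\cdot\vol(M) \]
yields a degree theorem with target $M$. We determine the locally symmetric spaces for which such an estimate holds.

\emph{Manifolds are oriented and, apart from boundaries and their collars, connected. Coefficients are real. Locally symmetric spaces are complete manifolds of non-compact type and finite volume, with the metric given by the Killing form.}

By Margulis's arithmeticity theorem, a locally symmetric space $M$ is finitely covered by a product whose factors are closed, non-compact of real rank one, or arithmetic. These factors contribute $0$, $1$, and their $\bbQ$-rank, respectively, to the \emph{$\bbQ$-rank} $\rk M$.

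\subsection{Main results}

Closed locally symmetric spaces have positive simplicial volume by work of Lafont and Schmidt~\cite{lafont} and Bucher-Karlsson~\cite{bucherSL}. L\"oh and Sauer proved that the simplicial volume vanishes in $\bbQ$-rank at least~$3$ \cite[Theorem~1.1]{ls}. They expected positivity in $\bbQ$-rank~$1$ and left $\bbQ$-rank~$2$ open.

In $\bbQ$-rank~$1$, positivity is known for amenable cusp groups~\cite{hilbert,bkk} and for quotients of products of rank one spaces~\cite{kk1}. The preprint~\cite{kk2} of Kim and Kim obtains it when there is no local factor $\bbH^2$, $\bbH^3$, $\SL_3(\bbR)/\SO(3)$, $\SL_4(\bbR)/\SO(4)$ or $\mathrm{Sp}_4(\bbR)/\mathrm U(2)$. To our knowledge, no case of $\bbQ$-rank~$2$ had been decided. We settle all remaining cases.

\begin{theorem}\label{thm:main}
For every $n$ there is $c_n>0$ such that every $n$-dimensional locally symmetric space $M$ with $\rk M\le2$ satisfies
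\[ \norm M\ge c_n\cdot\vol(M). \]
A locally symmetric space $M$ has positive simplicial volume if and only if $\rk M\le2$.
\end{theorem}

L\"oh and Sauer obtained their degree theorems from the Lipschitz simplicial volume $\lipvol M\ge\norm M$, which is defined by cycles with a uniform Lipschitz constant. For locally symmetric spaces it is positive, finite and proportional to the volume \cite[Theorem~1.5, Corollaries~1.6 and~1.9]{ls}. Strza{\l}kowski~\cite{strzalkowski} and Franceschini~\cite{franceschini} extended this proportionality principle beyond non-positive curvature. By Theorem~\ref{thm:main}, the two simplicial volumes agree up to a bounded factor in $\bbQ$-rank at most~$2$. We can sometimes say more.

\begin{theorem}[Proportionality principle]\label{thm:prop}
Let $M$ be an $n$-dimensional locally symmetric space with $\rk M\le2$ and universal cover $X$, and let $G=\operatorname{Isom}(X)^0$. Assume one of the following:
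\begin{enumerate}
\item $X$ is a product of real hyperbolic spaces.
\item The comparison map $H^n_{cb}(G)\to H^n_c(G)$ is injective.
\end{enumerate}
Then $\norm M=\lipvol M$.
\end{theorem}

For $\bbQ$-rank~$1$ quotients of products of rank one spaces, this is essentially due to Bucher, Kim and Kim~\cite{bkk}. Condition~(2) is conjectured to hold for every $X$~\cite{monodicm}. We have not been able to prove the equality without an additional assumption.

Gromov showed that products of three open manifolds have simplicial volume zero \cite[p.~59]{gromov}. Products of two open surfaces behave differently. Closed manifolds covered by $\bbH^2\times\bbH^2$ have simplicial volume $6\chi$ by Bucher-Karlsson~\cite{bucherHH}. Together with Theorem~\ref{thm:prop}, \cite[Theorem~1.5]{ls} and the Gauss--Bonnet formula, this gives:

\begin{corollary}\label{cor:surfaces}
If $S$ and $S'$ are non-compact hyperbolic surfaces of finite area, then $\norm{S\times S'}=6\,\chi(S)\,\chi(S')$.
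\end{corollary}

The same method gives a product inequality with no Lipschitz or curvature condition.

\begin{theorem}[Product inequality]\label{thm:product}
Let $M_1$ and $M_2$ be the interiors of compact manifolds of dimension at least~$2$ whose boundary components have amenable fundamental groups. Then $\norm{M_1}\cdot\norm{M_2}\le\norm{M_1\times M_2}$.
\end{theorem}

Every locally symmetric space $M$ is the interior of a compact manifold $W$. The relative simplicial volume $\norm{W,\partial W}\le\norm M$ does not depend on the choice of $W$. For this invariant the threshold is different.

\begin{theorem}\label{thm:relative}
With this notation, $\norm{W,\partial W}>0$ if and only if $\rk M\le1$.
\end{theorem}

Thus the product of two once-punctured tori has simplicial volume~$6$, while its compactification has relative simplicial volume~$0$. The vanishing comes from a general fact about discrete groups, which in degree~$2$ goes back to Bouarich~\cite{bouarich}.

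\begin{theorem}\label{thm:epi}
Let $\varphi:\Lambda\to\Gamma$ be an epimorphism of groups. For every $k$, the map $\varphi^*:H^k_b(\Gamma)\to H^k_b(\Lambda)$ has a left inverse of norm at most~$1$. In particular, it is an isometric injection.
\end{theorem}

Taking for $\Gamma$ the fundamental group of a closed hyperbolic $k$-manifold, we see that for every $k\ge2$ some finitely generated free group $F$ has $H^k_b(F)\ne0$. The extension theorem of Frigerio, Pozzetti and Sisto~\cite{fps} for hyperbolically embedded subgroups then gives the same for every non-abelian free group. For $k\ge4$ this has been a long-standing problem; see~\cite{fm}.

\subsection{Degree theorems}

The degree theorems of Connell--Farb~\cite{cf} and L\"oh--Sauer \cite[Theorem~1.10]{ls} for non-compact targets require a (coarse) Lipschitz condition on the map. In $\bbQ$-rank at most~$2$ no such condition is needed. For most targets of $\bbQ$-rank~$1$ this was observed in~\cite{kk2}.

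\begin{theorem}[Degree theorem]\label{thm:degree}
For every $n$ there is $C_n>0$ with the following property. Let $M$ be an $n$-dimensional locally symmetric space with $\rk M\le2$, and let $N$ be a complete Riemannian $n$-manifold with $\Ricci(N)\ge-(n-1)$. Then every proper continuous map $f:N\to M$ satisfies
\[ |\deg f|\le C_n\cdot\frac{\vol(N)}{\vol(M)}. \]
In particular, the minimal volume of $M$ is at least $\vol(M)/C_n$.
\end{theorem}

\begin{proof}
We have $|\deg f|\,c_n\vol(M)\le|\deg f|\,\norm M\le\norm N\le(n-1)^nn!\vol(N)$. For the last assertion, take $f$ to be the identity and vary the metric on the domain.
\end{proof}

\subsection*{Organization of this work}

Section~\ref{sec:cocycles} constructs suitable bounded volume cocycles. Section~\ref{sec:trees} gives a criterion for a bounded cocycle to vanish on $\ell^1$-cycles and proves Theorem~\ref{thm:product}. Theorems~\ref{thm:main} and~\ref{thm:prop} are proved in Section~\ref{sec:positivity}, and Theorems~\ref{thm:relative} and~\ref{thm:epi} in Section~\ref{sec:vanishing}.

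We use the following standard facts on bounded cohomology~\cite{gromov,frigerio}. The bounded cohomology of a connected manifold is naturally that of its fundamental group. Epimorphisms with amenable kernel induce isomorphisms. If a group $H$ acts freely on a non-empty set $E$, then the homogeneous complex $\ell^\infty(E^{*+1})^H$ computes $H^*_b(H)$.

\section{Bounded volume cocycles}\label{sec:cocycles}

\noindent
In this section we construct a bounded volume cocycle that vanishes on parallel sets. We then reduce lower bounds for the simplicial volume to a question about the ends. Throughout, $X$ is an $n$-dimensional symmetric space of non-compact type and $G=\operatorname{Isom}(X)^0$.

\subsection{Thin volume cocycles}

Let $P\subset G$ be a proper parabolic subgroup with unipotent radical $N_P$, and let $L$ be a Levi subgroup, so that $P=N_P\rtimes L$. Let $Y_L\subset X$ be the set of points whose Cartan involution preserves $L$. This is an $L$-orbit, namely the parallel set of the flats swept out by the split centre of $L$. We need the following facts \cite[Chapter~I.1]{bj}.
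\begin{enumerate}
\item[(P1)] The Levi subgroups of $P$ are the groups $uLu^{-1}$ with $u\in N_P$, and $X$ is the disjoint union of the sets $uY_L=Y_{uLu^{-1}}$.
\item[(P2)] If $P'\subset P$ is parabolic, then every Levi subgroup $L'$ of $P'$ lies in a Levi subgroup $L$ of $P$, and $Y_{L'}\subset Y_L$.
\item[(P3)] Parabolic subgroups are their own normalizers and form finitely many conjugacy classes.
\end{enumerate}

Let $\Vol(x_0,\dots,x_n)$ be the integral of $\dvol_X$ over the geodesic simplex with vertices $x_0,\dots,x_n$.

\begin{definition}
A \emph{volume cocycle} is a function $c=\Vol+\delta\beta$ on $X^{n+1}$, where $\beta:X^n\to\bbR$ is continuous and $G$-invariant. It is \emph{thin} if it is bounded and vanishes on $Y_L^{n+1}$ for every Levi subgroup $L$ of every proper parabolic subgroup.
\end{definition}

Thus volume cocycles are the continuous invariant cocycles on $X$ that correspond to $\dvol_X$ under the van Est isomorphism.

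\begin{proposition}\label{prop:thin}
Every $X$ has a thin volume cocycle.
\end{proposition}

\begin{proof}
Suppose that $X=X_1\times X_2$. Then each $Y_L$ is a product, and at least one factor has the form $Y_{L_i}\subset X_i$ for a proper parabolic subgroup. The van Est isomorphism is multiplicative, so the cup product of thin volume cocycles of the factors is a thin volume cocycle. We may therefore assume that $X$ is irreducible.

In each of three cases we use a $G$-equivariant family of simplices $\st(x_0,\dots,x_k)$ that is compatible with faces, and we put $c=\int_{\st(x_0,\dots,x_n)}\dvol_X$. The geodesic homotopy to the geodesic simplices shows that $c$ is a volume cocycle. It remains to see that the $n$-simplices have bounded volume, and that those with vertices in $Y_L$ lie in a submanifold of positive codimension.

\emph{Rank one.} We use geodesic simplices. Their volume is bounded~\cite{iy}, and $Y_L$ is a geodesic.

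\emph{$X=\SL_3(\bbR)/\SO(3)$.} We view $X$ as the projectivized cone of positive definite matrices and put $\st(x_0,\dots,x_k)(t)=[\sum t_ix_i]$, where $\det x_i=1$. The volume is bounded by Lemma~\ref{lem:sl3} below. Up to translation, $Y_L$ lies in the convex three-dimensional set of block diagonal matrices.

\emph{All other cases.} We use the barycentric simplices of Lafont and Schmidt. Consider the $G$-orbit in $\partial_\infty X$ determined by the sum of the positive roots. Let $\nu(x)$ be the probability measure on it that is invariant under the stabilizer of $x$. Let $B$ be the Busemann function. Then $\st(x_0,\dots,x_k)(t)$ is the unique minimum of
\[ x\longmapsto\sum_i t_i\int B(x,\theta)\,d\nu(x_i)(\theta). \]
This function has positive definite Hessian, so the minimum depends smoothly on $t$ and the vertices. The $n$-simplices have uniformly bounded volume by \cite[Section~3]{lafont}, which rests on the Jacobian estimate of Connell and Farb~\cite{cf}.

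Let $x\in Y_L$, with Cartan decomposition $\mathfrak g=\mathfrak k\oplus\mathfrak p$. Choose a maximal abelian subspace $\mathfrak a\subset\mathfrak p$ and simple roots for which $P$ and $L$ are standard. Let $\alpha$ be a simple root that is not a root of $L$. Let $H\in\mathfrak a$ satisfy $\alpha(H)=1$ and be annihilated by the other simple roots. Then $\operatorname{ad}H$ has integer eigenvalues and vanishes on the Lie algebra of $L$.

Multiplication by $(-1)^j$ on the $j$-eigenspace is an automorphism of $\mathfrak g$ that commutes with the Cartan involution. It induces an isometry $\tau\ne\mathrm{id}$ of $X$ that fixes $Y_L$ pointwise. Since $\tau$ normalizes $G$ and acts trivially on $\mathfrak a$, we have $\tau_*\nu(y)=\nu(\tau y)$ for all $y$. Hence $\tau$ commutes with $\st$, and simplices with vertices in $Y_L$ lie in the fixed point set of $\tau$.
\end{proof}

The following bound is due to Bucher-Karlsson~\cite{bucherSL}. We include a short proof.

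\begin{lemma}\label{lem:sl3}
The convex $5$-simplices in $\SL_3(\bbR)/\SO(3)$ have bounded volume.
\end{lemma}

\begin{proof}
Each vertex is a sum of three positive matrices of rank one. By Carath\'eodory's theorem, it suffices to treat simplices spanned by six linearly independent matrices $R_i=v_iv_i^{T}$. Let $J=\det(R_1,\dots,R_6)$ and $p_{ijk}=\det(v_i,v_j,v_k)$. The invariant measure on the cone is $\det(S)^{-2}dS$, so the volume is a constant multiple of
\[ |J|\int_{\sum u_i=0}\frac{du}{D(u)^2},\qquad D(u)=\det\sum_i e^{u_i}R_i=\sum_{i<j<k}p_{ijk}^2\,e^{u_i+u_j+u_k}. \]
By the classical identity behind Pascal's theorem, $J$ is, for any labelling, a constant multiple of $p_{123}p_{145}p_{246}p_{356}-p_{124}p_{135}p_{236}p_{456}$.

Suppose that all $|v_i|\le1$, and label so that $u_1\ge\dots\ge u_6$. Then $p_{123}^2+p_{124}^2\ge\kappa J^2$ for a universal $\kappa>0$, and $2(u_1+u_2+u_4)\ge u_1-u_6$. Hence
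\[ D(u)\ge\kappa J^2e^{(\max u_i-\min u_i)/2}. \]
In particular, $D$ attains a minimum on the hyperplane $\sum u_i=0$. Rescaling the $v_i$, we may assume that it does so at $0$. Applying an element of $\mathrm{GL}_3(\bbR)$, we may also assume $\sum R_i=1$. Now $|v_i|\le1$ and $D\ge1$. The two lower bounds for $D$ show that the volume is at most $\const\cdot|J|\,(1+|\log|J||)^5$. This is bounded because $|J|$ is.
\end{proof}

\subsection{Evaluation on fundamental cycles}

Let $M=\Gamma\backslash X$ with $\Gamma\subset G$. A bounded volume cocycle $c$ defines a bounded singular cocycle $c_M$ on $M$, by evaluation on the vertices of a lift.

\begin{lemma}\label{lem:z0}
There is a locally finite fundamental cycle $z_0$ of $M$ with $|z_0|_1<\infty$ such that $\langle c_M,z_0\rangle=\vol(M)$ for every bounded volume cocycle $c$.
\end{lemma}

\begin{proof}
By \cite[Corollary~1.9, Remark~4.11, Proposition~4.4]{ls}, there is a locally finite fundamental cycle $z_0$ of finite norm, made of geodesic simplices with a uniform Lipschitz constant, on which $\dvol_M$ integrates to $\vol(M)$. Write $c=\Vol+\delta\beta$. Being continuous and invariant, $\beta$ is bounded on tuples of bounded diameter. So $\langle\delta\beta,z_0\rangle=\langle\beta,\partial z_0\rangle=0$ by absolute convergence.
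\end{proof}

An \emph{$\ell^1$-cycle} is a singular cycle with absolutely summable coefficients; it need not be locally finite. Coboundaries of bounded cochains vanish on $\ell^1$-cycles. The next lemma holds for arbitrary manifolds.

\begin{lemma}\label{lem:ends}
Let $M$ be the interior of a compact $n$-manifold $W$, and let $U\subset M$ be an open collar of $\partial W$. Let $f$ be a bounded $n$-cocycle on $M$ that vanishes on all $\ell^1$-cycles in $U$. Then every locally finite fundamental cycle $z_0$ of finite norm satisfies $|\langle f,z_0\rangle|\le\supn f\cdot\norm M$.
\end{lemma}

\begin{proof}
Let $z$ be another such cycle. Then $z-z_0=\partial b$ for a locally finite chain $b$. Write $b=b'+b''$, where $b'$ consists of the finitely many simplices that meet the compact set $M-U$. The cycle $\partial b''=z-z_0-\partial b'$ lies in $U$ and has finite norm. Therefore $\langle f,z_0\rangle=\langle f,z\rangle$, and we take the infimum over $z$.
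\end{proof}

\section{\texorpdfstring{$\ell^1$}{l1}-cycles and actions on trees}\label{sec:trees}

\noindent
In $\bbQ$-rank~$2$ the volume class is non-trivial in the bounded cohomology of the end, as Theorem~\ref{thm:epi} shows. We will nevertheless prove that it vanishes on all $\ell^1$-cycles there. The reason is that on a tree, bounded $3$-cocycles are bounded pointwise limits of coboundaries. The use of medians below is modelled on the aligned chains of Bucher and Monod~\cite{bm}.

Throughout this section a group $\Pi$ acts on a simplicial tree $T$ with vertex set $V$. We write $d$ for the homogeneous coboundary of functions on $V^{p+1}$.

\subsection{Approximation of cocycles}

\begin{lemma}\label{lem:tree}
Let $\Pi$ act by linear isometries on a normed space $Z$. Let $u:V^4\to Z$ be bounded, alternating and equivariant, with $du=0$. Then for $0<\varepsilon<1$ there are bounded, alternating, equivariant maps $w_\varepsilon:V^3\to Z$ such that
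\[ \supn{dw_\varepsilon}\le\supn u\qquad\text{and}\qquad dw_\varepsilon\to u\ \text{ pointwise as }\varepsilon\to0. \]
\end{lemma}

\begin{proof}
Let $C_*$ be the oriented chain complex of the full simplex on $V$. So $[v_0,\dots,v_k]$ is alternating and is zero if two vertices coincide. We regard alternating maps as linear maps on $C_*$.

\emph{Step 1: a primitive of linear growth.} For a simplex $\sigma$, let $K_\sigma$ be the average of the cone operators $y\mapsto[v,y]$ over the vertices $v$ of $\sigma$. Then $\partial K_\sigma y=y$ for cycles $y$ of positive degree. Let $\gamma[v,v']\in C_1$ be the sum of the edges of the geodesic from $v$ to $v'$. Since $T$ is a tree, $\gamma\partial=0$ on $C_2$. On $1$-simplices $\sigma$ and $2$-simplices $\tau$ define
\[ h_1\sigma=K_\sigma(\sigma-\gamma\sigma),\qquad h_2\tau=K_\tau(\tau-h_1\partial\tau). \]
These maps are equivariant, $\partial h_1=1-\gamma$, and $\partial h_2=1-h_1\partial$. For $\sigma\in C_3$ the chain $\sigma-h_2\partial\sigma$ is thus a cycle, hence a boundary. So $w=u\circ h_2$ satisfies
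\[ dw=u,\qquad\norm{w(\tau)}\le(4+3\diam\tau)\,\supn u. \]

\emph{Step 2: cutting the tree.} Let $\omega\subset V$. A \emph{piece} is the closure of a component of the topological space $T-\omega$. The nearest point projection $r_A$ to a piece $A$ induces a chain map of $C_*$.

Let $\sigma=[v_0,\dots,v_k]$ with $k\ge2$, and let $m$ be the median of $v_0,v_1,v_2$. Suppose that $r_A\sigma\ne0$. Then $r_Av_0,r_Av_1,r_Av_2$ are distinct. The geodesic between two of them is part of the geodesic between the corresponding $v_i$, so their median is again $m$. Hence $A$ contains two edges at $m$. This forces $m\notin\omega$, and $A$ is the unique piece containing $m$.

It follows that $S_\omega\sigma=\sum_Ar_A\sigma$ is either zero or a single simplex. In the second case, its $i$-th vertex is the first point of $\omega$ on the geodesic from $m$ to $v_i$, or $v_i$ if there is none. We have $\partial S_\omega=S_\omega\partial$ on $C_3$. Moreover, $S_\omega\sigma$ depends only on the intersection of $\omega$ with the finite convex hull of $\sigma$, and it equals $\sigma$ if this intersection is empty.

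\emph{Step 3: averaging.} Let $\omega$ contain each vertex independently with probability $\varepsilon$, and put $w_\varepsilon(\tau)=\bbE\,w(S_\omega\tau)$. This expectation is a finite sum, and $w_\varepsilon$ is equivariant. The expected distance from $m$ to the first point of $\omega$ along a geodesic is at most $1/\varepsilon$. So Step~1 gives $\supn{w_\varepsilon}\le(4+9/\varepsilon)\supn u$. Finally,
\[ dw_\varepsilon(\sigma)=\bbE\,u(S_\omega\sigma). \]
The right-hand side has norm at most $\supn u$ and tends to $u(\sigma)$ as $\varepsilon\to0$.
\end{proof}

\subsection{A vanishing criterion}

Let $U$ be a connected manifold with $\Pi=\pi_1(U)$. Let $E$ be a $\Pi$-set and $\phi:\widetilde U\to E$ an equivariant map. Write $B^q=\ell^\infty(E^{q+1})$, with coboundary $\delta$. An invariant cocycle $c\in B^n$ gives a bounded singular cocycle $\phi^*c$ on $U$, by evaluation on vertices.

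\begin{proposition}\label{prop:criterion}
Let $n\ge3$. Assume that there are bounded, alternating, equivariant maps $b_p:V^{p+1}\to B^{n-1-p}$ for $p=0,1,2$ such that
\begin{equation}\label{eq:zigzag}
\delta b_0(v)=c\ \text{ for all }v\in V,\qquad\delta b_1=db_0,\qquad\delta b_2=db_1.
\end{equation}
Then $\phi^*c$ vanishes on all $\ell^1$-cycles in $U$.
\end{proposition}

\begin{proof}
As $\Pi$ acts freely on $\widetilde U$, there is an equivariant map $\psi:\widetilde U\to V$. For a bounded equivariant map $F:V^{p+1}\to B^q$, define a bounded singular cochain on $U$ by
\[ F^\sharp(\sigma)=F(\psi x_0,\dots,\psi x_p)(\phi x_p,\dots,\phi x_{p+q}), \]
where $x_0,\dots,x_{p+q}$ are the vertices of a lift of $\sigma$. As for cup products,
\[ \delta(F^\sharp)=(dF)^\sharp+(-1)^p(\delta F)^\sharp. \]
With $u=db_2$, the relations~\eqref{eq:zigzag} give
\[ \phi^*c=\delta\bigl(b_0^\sharp+b_1^\sharp-b_2^\sharp\bigr)+u^\sharp. \]
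We have $du=0$ and $\delta u=ddb_1=0$. So Lemma~\ref{lem:tree} applies to $u$, with $Z$ the space of cocycles in $B^{n-3}$. Since $\delta w_\varepsilon=0$, the cochain $(dw_\varepsilon)^\sharp=\delta(w_\varepsilon^\sharp)$ vanishes on $\ell^1$-cycles. These cochains are uniformly bounded and converge pointwise to $u^\sharp$. By dominated convergence, $u^\sharp$ vanishes on $\ell^1$-cycles as well.
\end{proof}

To verify the hypothesis, it suffices to construct $b_1$, and then $b_2$, on ordered tuples of distinct vertices. Indeed, the right-hand sides in~\eqref{eq:zigzag} are alternating, so we can extend by zero and alternate at each stage.

\subsection{Proof of the product inequality}

\begin{proof}[Proof of Theorem~\ref{thm:product}]
Let $W_i$ be the given compactification of $M_i$ and $\Gamma_i=\pi_1(W_i)$. By L\"oh's finiteness criterion \cite[Section~6]{loeh}, $M_i$ has a locally finite fundamental cycle $z_i$ of finite norm. The distance from $z_i$ to the boundaries of finite chains is at least $\norm{M_i}$. By the Hahn--Banach theorem there is a cocycle $f_i$ with $\supn{f_i}\le1$ and $\langle f_i,z_i\rangle\ge\norm{M_i}$.

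The cross product $z_1\times z_2$ is a locally finite fundamental cycle of finite norm. The cocycle $f=f_1\times f_2$ has norm at most~$1$. Because the natural Eilenberg--Zilber homotopies are bounded in each degree,
\[ |\langle f,z_1\times z_2\rangle|=\langle f_1,z_1\rangle\cdot\langle f_2,z_2\rangle\ge\norm{M_1}\cdot\norm{M_2}. \]
By Lemma~\ref{lem:ends}, it remains to show that $f$ vanishes on the $\ell^1$-cycles of each component $U$ of a collar of $\partial(W_1\times W_2)$.

Put $E=\Gamma_1\times\Gamma_2$. The bounded class of $f$ is induced by a cocycle $c=c_1\cup c_2$ on $E$, where $c_i$ is a bounded invariant cocycle on $\Gamma_i$. Cut the boundary along $\partial W_1\times\partial W_2$. Then $\Pi=\pi_1(U)$ acts on the dual tree $T$ of the induced decomposition of the universal cover.

A bounded cocycle of positive degree on $E$ that is invariant under an amenable subgroup has an invariant primitive of no larger norm: average the cone operator over the subgroup. Each vertex stabilizer has amenable image in $\Gamma_1$ or in $\Gamma_2$. So it leaves invariant a primitive of $c_1$ or of $c_2$, and hence a primitive of $c$ of norm at most $\supn{c_1}\supn{c_2}$. Choosing one for each orbit of vertices gives $b_0$.

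The stabilizer of a tuple of at least two distinct vertices fixes an edge, and so has amenable image in $\Gamma_1\times\Gamma_2$. Choosing primitives orbit by orbit gives $b_1$ and then $b_2$. Now Proposition~\ref{prop:criterion} applies.
\end{proof}

\section{Positivity in \texorpdfstring{$\bbQ$}{Q}-rank at most two}\label{sec:positivity}

\noindent
We show that thin volume cocycles vanish on the $\ell^1$-cycles of the ends. There are three steps:
\begin{enumerate}
\item We choose primitives that are invariant under parabolic subgroups and vanish on their parallel sets.
\item We compare these primitives along the edges and around the apartments of the Tits building.
\item We fill loops in the building by boundedly many apartments, and obtain the maps required by Proposition~\ref{prop:criterion}.
\end{enumerate}
The last step uses the Solomon--Tits basis of the homology of the building. Apartments play a related role in Monod's flatmate complex~\cite{flatmates}.

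\subsection{The structure of the ends}

All our invariants are multiplicative under finite covers. We may therefore work in the following situation.

\begin{setup}\label{setup}
The space $M=\Gamma\backslash X$, with $\Gamma\subset G$, is a product of closed, real rank one, and arithmetic factors, and $r=\rk M$. We compactify the real rank one factors by adding cusp cross-sections, and the arithmetic factors as in Borel--Serre. Let $W$ be the product of these compactifications, $\overline X$ its universal cover, and $U\subset M$ an open collar of $\partial W$.

Let $\Delta$ be the join of the rational Tits buildings of the factors. Here a real rank one factor contributes the discrete set of its parabolic fixed points, and a closed factor contributes nothing. The following facts are standard; see~\cite{bs} and \cite[Part~III]{bj}.
\begin{enumerate}
\item[(B1)] $\Delta$ is a spherical building of dimension $r-1$ with a type-preserving action of $\Gamma$. Each non-empty simplex $s$ determines a proper parabolic subgroup $P_s\subset G$. This assignment is equivariant and reverses inclusions. In particular, the stabilizer of $s$ in $\Gamma$ lies in $P_s$.
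\item[(B2)] If $e,e'$ are opposite chambers, then $P_e\cap P_{e'}$ is a Levi subgroup of $P_s$ for every chamber $s$ of the apartment containing $e$ and $e'$.
\item[(B3)] The strata of codimension $k\ge1$ of the manifold with corners $\overline X$ are indexed by the $(k-1)$-simplices of $\Delta$, equivariantly and compatibly with incidence. The boundary $\partial\overline X$ is homotopy equivalent to $\Delta$.
\end{enumerate}
\end{setup}

\subsection{Primitives for parabolic subgroups}

From now on all groups are regarded as discrete. Let $E$ be the set $G$ with the left translation action, and let $B^q=\ell^\infty(E^{q+1})$. Fix $o\in X$. We pull volume cocycles back to $E$ along $g\mapsto go$, and write $E_L$ for the preimage of $Y_L$. For a proper parabolic subgroup $P$ and a Levi subgroup $L$, define subcomplexes of $B^*$ by
\begin{align*}
D^q(L)&=\bigl\{f\in(B^q)^L;~f=0\text{ on }E_L^{q+1}\bigr\},\\
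D^q(P)&=\bigl\{f\in(B^q)^P;~f=0\text{ on }E_{L'}^{q+1}\text{ for every Levi subgroup }L'\text{ of }P\bigr\}.
\end{align*}
A thin volume cocycle lies in $D^n(P)$ for every $P$.

\begin{lemma}\label{lem:carriers}
\begin{enumerate}
\item If $L$ is a Levi subgroup of $P$, then $D^*(P)\subset D^*(L)$. If $P'\subset P$, then $D^*(P)\subset D^*(P')$.
\item There is a constant $C=C(X)$ such that every cocycle $f$ of degree between $1$ and $n$ in one of these complexes has a primitive in the same complex of norm at most $C\supn f$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first part follows from the definitions and (P2). By (P1), the complex $D^*(P)$ is the kernel of the restriction map
\[ \ell^\infty(E^{*+1})^P\longrightarrow\ell^\infty(E_L^{*+1})^L. \]
This map is surjective: the sets $uE_L$ with $u\in N_P$ are disjoint, so we can extend an $L$-invariant function $N_P$-invariantly to the sets $(uE_L)^{q+1}$ and by zero elsewhere. In cohomology it induces the restriction $H_b^*(P)\to H_b^*(L)$. This is an isomorphism, because $N_P$ is nilpotent and $L\to P/N_P$ is an isomorphism. Hence $D^*(P)$ is acyclic. The same argument with $L$ in place of $P$ shows that $D^*(L)$ is acyclic.

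These are complexes of Banach spaces, so the open mapping theorem gives a constant for each of them. By (P1) and (P3), there are only finitely many up to translation by $G$.
\end{proof}

\subsection{The main estimate}

\begin{theorem}\label{thm:estimate}
In Setup~\ref{setup}, assume $r\le2$, and let $c$ be a thin volume cocycle. Then $c_M$ vanishes on all $\ell^1$-cycles in $U$, and hence
\[ \norm M\ge\frac{\vol(M)}{\supn c}. \]
If $r\le1$, then $c_M|_U$ is the coboundary of a bounded cochain.
\end{theorem}

\begin{proof}
The inequality follows from the first assertion by Lemmas~\ref{lem:z0} and~\ref{lem:ends}. For $r=0$ the set $U$ is empty. Otherwise we replace $U$ by one of its finitely many components and put $\Pi=\pi_1(U)$. This group acts on $E$ and $\Delta$ through $\Gamma$. Since it acts freely on $\widetilde U$, the map $\widetilde U\to X$ has an equivariant lift $\phi:\widetilde U\to E$. We have $c_M|_U=\phi^*c$.

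If $r=1$, then $\Pi$ fixes a vertex $a$ of $\Delta$ by (B3). By Lemma~\ref{lem:carriers}, $c$ has a bounded $P_a$-invariant primitive, which proves the theorem in this case.

Now let $r=2$, so that $n\ge4$. The corners of $W$ are disjoint two-sided hypersurfaces in $\partial W$. Their lifts decompose the universal cover of $\partial W$. Let $T$ be the dual tree, with vertex set $V$. By (B3), there is a $\Pi$-equivariant map $T\to\Delta$, written $v\mapsto\bar v$, that sends edges to edges.

The building $\Delta$ is a bipartite graph of diameter $m$ and girth $2m$ for some $m\ge2$. Its chambers are the edges, which we orient by type, and its apartments are the circuits of length $2m$. For an edge $e$, the edges not opposite to $e$ form a spanning tree $\Delta_e$ of diameter at most $2m-1$. If $e'$ is opposite to $e$, the unique circuit in $\Delta_e\cup e'$ is the apartment through $e$ and $e'$. Let $A(e,e')$ be this circuit, viewed as a $1$-cycle in which $e'$ has coefficient~$1$. Every simplicial $1$-cycle $y$ in $\Delta$ then satisfies
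\begin{equation}\label{eq:tits}
y=\sum_{e'\text{ opposite to }e}y(e')\,A(e,e'),
\end{equation}
because the difference of the two sides is a cycle in $\Delta_e$.

\emph{Primitives on the building.} Using Lemma~\ref{lem:carriers}, we successively choose the following cochains, and extend $\beta_0$ and $\beta_1$ linearly to chains of $\Delta$.
\begin{itemize}
\item For each vertex $a$, we choose $\beta_0(a)\in D^{n-1}(P_a)$ with $\delta\beta_0(a)=c$.
\item For each edge $e$, the cochain $\beta_0(\partial e)$ is a cocycle in $D^{n-1}(P_e)$. We choose $\beta_1(e)\in D^{n-2}(P_e)$ with $\delta\beta_1(e)=\beta_0(\partial e)$.
\item For opposite edges $e,e'$, put $L=P_e\cap P_{e'}$. By (B2), the cochain $\beta_1(A(e,e'))$ lies in $D^{n-2}(L)$. It is a cocycle, since $A(e,e')$ is a cycle. We choose $\beta_2(e,e')\in D^{n-3}(L)$ with $\delta\beta_2(e,e')=\beta_1(A(e,e'))$.
\end{itemize}
The stabilizers of $a$, $e$ and $(e,e')$ in $\Gamma$ lie in $P_a$, $P_e$ and $L$, respectively. So we may choose on orbit representatives and extend $\Gamma$-equivariantly. By Lemma~\ref{lem:carriers}(2), all these cochains can be taken uniformly bounded.

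\emph{Primitives on the tree.} Let $v_0\ne v_1$ be vertices of $T$. Let $e(v_0,v_1)$ be the image in $\Delta$ of the first edge of the geodesic from $v_0$ to $v_1$. Let $q(v_0,v_1)$ be the $1$-chain given by the path from $\bar v_0$ to $\bar v_1$ in the spanning tree $\Delta_{e(v_0,v_1)}$. Put
\[ p(v_0,v_1)=\tfrac12\bigl(q(v_0,v_1)-q(v_1,v_0)\bigr),\qquad p(v_0,v_0)=0. \]
The map $p$ is equivariant and alternating. It satisfies $\partial p(v_0,v_1)=\bar v_1-\bar v_0$ and $|p(v_0,v_1)|_1\le2m$. Define
\[ b_0(v)=\beta_0(\bar v),\qquad b_1(v_0,v_1)=\beta_1\bigl(p(v_0,v_1)\bigr). \]
Then $\delta b_0(v)=c$ and $\delta b_1=db_0$.

For distinct $v_0,v_1,v_2$, the chain $y=dp(v_0,v_1,v_2)$ is a cycle in $\Delta$ with $|y|_1\le6m$. With $e=e(v_0,v_1)$, put
\[ b_2(v_0,v_1,v_2)=\sum_{e'\text{ opposite to }e}y(e')\,\beta_2(e,e'). \]
By~\eqref{eq:tits}, we have $\delta b_2(v_0,v_1,v_2)=\beta_1(y)=db_1(v_0,v_1,v_2)$. The maps $b_0,b_1,b_2$ are bounded and equivariant. After alternating $b_2$, they satisfy the hypothesis of Proposition~\ref{prop:criterion}.
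\end{proof}

\subsection{Conclusion of the proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
There are finitely many symmetric spaces $X$ in each dimension. So the inequality follows from Proposition~\ref{prop:thin} and Theorem~\ref{thm:estimate}.

For $r\ge3$ the vanishing is \cite[Theorem~1.1]{ls}, which is stated for arithmetic lattices. Its proof applies equally in Setup~\ref{setup}. Namely, $\Delta$ is simply connected, so $\pi_1(\partial W)\to\pi_1(W)$ is an isomorphism. Moreover, $\Gamma$ has cohomological dimension $n-r$, since $\Delta$ is a wedge of $(r-1)$-spheres. As $n\ge6$, there is a finite model of $B\Gamma$ of dimension at most $n-2$. These two properties imply $\norm M=0$ \cite[Lemma~5.6, Corollary~5.4]{ls}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:prop}]
Let $v_X$ be the infimum of $\supn c$ over all volume cocycles. Closed quotients of $X$ exist~\cite{borel}, and their simplicial volume is their volume divided by $v_X$~\cite{bucherprop}. So $\lipvol M=\vol(M)/v_X$ by \cite[Theorem~1.5]{ls}. It therefore suffices to prove $\norm M\ge\vol(M)/\supn c$ for every bounded volume cocycle $c$.

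In case~(2), the cocycle $c$ differs from a thin one by the coboundary of a bounded invariant cochain. Thus $c_M$ vanishes on the $\ell^1$-cycles in $U$ by Theorem~\ref{thm:estimate}, and Lemmas~\ref{lem:z0} and~\ref{lem:ends} apply.

In case~(1) we use reflections, following the approach of~\cite{bkk}. Let $R$ be the finite group generated by one hyperplane reflection in each factor. Let $\operatorname{sgn}$ be the orientation character. Then
\[ \bar c=\frac1{|R|}\sum_{\rho\in R}\operatorname{sgn}(\rho)\,\rho^*c \]
is a volume cocycle with $\supn{\bar c}\le\supn c$, and $g^*\bar c=\operatorname{sgn}(g)\,\bar c$ for all $g\in GR$. Each $Y_L$ projects to a geodesic in some factor, so it is fixed pointwise by a reflection in $GR$. Hence $\bar c$ is thin, and Theorem~\ref{thm:estimate} applies.
\end{proof}

\section{Vanishing results for the relative simplicial volume}\label{sec:vanishing}

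\noindent
An epimorphism of groups need not split, but we show that it always has a multiplicative section with values in means. This yields Theorem~\ref{thm:epi}, from which we deduce Theorem~\ref{thm:relative}.

\subsection{Epimorphisms and bounded cohomology}

For a group $\Lambda$, let $\calm(\Lambda)$ be the weak-$*$ compact convex set of means on $\ell^\infty(\Lambda)$. We identify elements of $\Lambda$ with point masses. The convolution
\[ (\mu\nu)(f)=\mu\bigl(a\mapsto\nu(b\mapsto f(ab))\bigr) \]
is associative, and $\mu\mapsto\mu\nu$ is continuous and affine for fixed $\nu$. The first half of the next proof is the classical description of minimal left ideals in compact affine right topological semigroups; see~\cite{bjm}.

\begin{lemma}\label{lem:section}
Let $\varphi:\Lambda\to\Gamma$ be an epimorphism. There are means $\mu_g\in\calm(\Lambda)$, for $g\in\Gamma$, such that $\mu_g$ gives mass $1$ to $\varphi^{-1}(g)$ and $\mu_g\mu_h=\mu_{gh}$ for all $g,h\in\Gamma$.
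\end{lemma}

\begin{proof}
Let $\calm\subset\calm(\Lambda)$ consist of the means that give mass $1$ to $\ker\varphi$. It is a compact convex subsemigroup, and $\Lambda$ acts on it by conjugation.

The left ideals $\calm x$ are compact and convex. By Zorn's lemma there is thus a minimal left ideal $I\subset\calm$, and it is compact and convex. For $x\in I$, the continuous affine map $y\mapsto yx$ of $I$ has a fixed point by the Markov--Kakutani theorem. Its fixed points form a left ideal, which must be all of $I$. Hence
\begin{equation}\label{eq:leftzero}
yx=y\qquad\text{for all }x,y\in I.
\end{equation}
Fix $p\in I$. Then $pp=p$, and $pxp=p$ for all $x\in\calm$, because $xp\in I$.

Let $s\in\Lambda$ and $p'=sps^{-1}$. The left ideal $sIs^{-1}$ also satisfies~\eqref{eq:leftzero}, and it contains $pp'$ and $pxp'$ for every $x\in\calm$. Therefore
\begin{equation}\label{eq:absorb}
pp'=(pp')(pxp')=(pp'p)\,xp'=pxp'.
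\end{equation}

Choose $s_g\in\varphi^{-1}(g)$ and put $\mu_g=p\,s_g\,p$. This mean gives mass $1$ to $\varphi^{-1}(g)$. Given $g,h\in\Gamma$, let $x=s_g\,p\,s_hs_{gh}^{-1}\in\calm$ and $p'=s_{gh}\,p\,s_{gh}^{-1}$. By~\eqref{eq:absorb},
\[ \mu_g\mu_h=p\,s_g\,p\,s_h\,p=p\,x\,p's_{gh}=p\,p's_{gh}=p\,s_{gh}\,p=\mu_{gh}.\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:epi}]
We use inhomogeneous cochains and write means as integrals. Define $\Theta:\ell^\infty(\Lambda^k)\to\ell^\infty(\Gamma^k)$ by
\[ \Theta f(g_1,\dots,g_k)=\int\!\cdots\!\int f(a_1,\dots,a_k)\,d\mu_{g_k}(a_k)\cdots d\mu_{g_1}(a_1), \]
where $a_k$ is integrated first and $a_1$ last. Then $\norm\Theta\le1$ and $\Theta\circ\varphi^*=\mathrm{id}$.

We check that $\Theta\delta f=\delta\Theta f$ term by term. The first and the last term of $\delta f(a_1,\dots,a_{k+1})$ do not depend on $a_1$ and $a_{k+1}$, respectively, so they give the corresponding terms of $\delta\Theta f$. In the term $f(\dots,a_ia_{i+1},\dots)$, integrating over $a_{k+1},\dots,a_{i+2}$ leaves a bounded function of $a_1,\dots,a_{i-1}$ and the product $a_ia_{i+1}$. By the definition of convolution, the next two integrations apply the mean $\mu_{g_i}\mu_{g_{i+1}}=\mu_{g_ig_{i+1}}$ to its last variable. So this term gives $\Theta f(\dots,g_ig_{i+1},\dots)$. Thus $\Theta$ is a cochain map, and it induces the required left inverse.
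\end{proof}

\subsection{Manifolds with \texorpdfstring{$\pi_1$}{pi1}-surjective boundary}

\begin{corollary}\label{cor:surjective}
Let $W$ be a compact $n$-manifold with non-empty connected boundary such that $\pi_1(\partial W)\to\pi_1(W)$ is surjective. If $\norm{\partial W}=0$, then $\norm{W,\partial W}=0$.
\end{corollary}

\begin{proof}
Suppose that $\norm{W,\partial W}>0$. By the Hahn--Banach theorem, some class in $H^n_b(W,\partial W)$ is non-zero on the fundamental class. In the exact sequence
\[ H_b^{n-1}(\partial W)\longrightarrow H^n_b(W,\partial W)\longrightarrow H^n_b(W)\longrightarrow H^n_b(\partial W) \]
the last map is injective by Theorem~\ref{thm:epi}. So the first map is surjective. Hence some bounded class is non-zero on $[\partial W]$, which means that $\norm{\partial W}>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:relative}]
We work in Setup~\ref{setup}. If $r\ge2$, then $\partial\overline X\simeq\Delta$ is connected. So $\partial W$ is connected and $\pi_1(\partial W)\to\pi_1(W)$ is surjective. The simplicial volume of $M$ is finite by Lemma~\ref{lem:z0}, and this forces $\norm{\partial W}=0$ \cite[p.~17]{gromov}. Now Corollary~\ref{cor:surjective} gives $\norm{W,\partial W}=0$.

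Let $r\le1$, and let $c$ be a thin volume cocycle. By Theorem~\ref{thm:estimate}, $c_M|_U=\delta\beta$ for a bounded cochain $\beta$. Extend $\beta$ by zero to the simplices not contained in $U$. Then $f=c_M-\delta\beta$ is a bounded cocycle of the pair $(M,U)$, and $\langle f,z_0\rangle=\vol(M)$ for the cycle $z_0$ of Lemma~\ref{lem:z0}. The finitely many terms of $z_0$ that are not contained in $U$ form a fundamental cycle of $(M,U)$. This pair is homotopy equivalent to $(W,\partial W)$, so $\vol(M)\le\supn f\cdot\norm{W,\partial W}$.
\end{proof}

\end{document}
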